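\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\title[Poincar\'e duality for orbifolds]{Poincar\'e duality for classifying spaces of orbifolds: the full range of coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\SSS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\CMon}{CMon}
\DeclareMathOperator{\LMod}{LMod}
\DeclareMathOperator*{\colim}{colim}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
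\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
In \cite{Cheng} Cheng proved Poincar\'e duality in Morava $K$-theory for the Borel construction of an almost free action of a compact Lie group on a closed manifold. We determine all actions and all spectra for which such a duality holds with local coefficients. The action must be almost free, and at each prime dividing the order of a stabilizer the spectrum must split into finitely many monochromatic pieces. We also determine the stable $\infty$-categories in which duality holds for orbifolds with higher isotropy, and show that duality for $m$-orbifolds does not imply duality for $(m+1)$-orbifolds. This disproves the bootstrap conjecture of Carmeli, Schlank and Yanovski, at every level $m\geq1$ and every prime.
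\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{Equivariant duality}
A closed manifold satisfies Poincar\'e duality in every homology theory, once one twists by its tangent bundle. The classifying space of an orbifold does not, as the integral homology of $BC_p$ already shows. The choice of coefficients therefore matters.

Let a compact Lie group $G$ act smoothly on a non-empty closed manifold $M$. Write $X=EG\times_GM$, and let $\tau$ be the virtual bundle $TM-\g$ over $X$, where $\g$ is the adjoint representation. The action is \emph{almost free} if all stabilizers are finite. In that case $X$ is the classifying space of the orbifold $[M/G]$, and by Pardon \cite{Pardon} every closed orbifold arises in this way. Extending the self-duality of $BG$ for finite $G$ due to Greenlees and Sadofsky \cite{GS}, Cheng \cite[Theorem 1.1]{Cheng} proved that for almost free actions
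\begin{equation}\label{cheng}
K(n)_*(X)\cong\widetilde{K(n)}{}^{-*}(X^{-\tau}).
\end{equation}
Abouzaid and Blumberg \cite{AB} and Abouzaid, McLean and Smith \cite{AMS1,AMS2} reproved this in greater generality for use in symplectic topology. Their versions cover mod $p^k$ Morava $K$-theories and $K(n)$-local coefficients. All of these results give sufficient conditions for duality. Our main theorem gives a necessary and sufficient one.

For any action and any local system of spectra $L$ on $X$ there is a duality map
\begin{equation}\label{duality}
\lambda_L:\colim_X\,(L\wedge S^{-\tau})\longrightarrow\lim_XL,
\end{equation}
recalled in section \ref{sec:tate}. For $L=E\wedge S^\tau$ it is Cheng's map $E\wedge X_+\to F(X^{-\tau},E)$. We say that the action \emph{satisfies Poincar\'e duality in $E$-theory} if $\lambda_{E\wedge L}$ is an equivalence for every $L$.

\begin{definition}
Let $p$ be a prime, and let $T(n)$ be the telescope of a $v_n$-self map of a finite $p$-local spectrum of type $n$. A spectrum $E$ is \emph{$p$-split} if
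\[E\simeq E_0\vee E_1\vee\dots\vee E_N\]
for some finite $N$, where $p$ is invertible on $E_0$ and, for $n\geq1$, $E_n$ lies in the thick ideal generated by $T(n)$.
\end{definition}

\begin{theorem}\label{main}
Let $G$ be a compact Lie group acting smoothly on a non-empty closed manifold $M$, and let $E$ be any non-zero spectrum. The following are equivalent:
\begin{enumerate}[(a)]
\item The action satisfies Poincar\'e duality in $E$-theory.
\item The action is almost free, and $E$ is $p$-split for every prime $p$ that divides the order of a stabilizer.
\end{enumerate}
If $E$ is a homotopy ring spectrum, they are also equivalent to:
\begin{enumerate}[(a)]\setcounter{enumi}{2}
\item There is a fundamental class, that is, an element of $\widetilde E_0(X^{-\tau})$ which $\lambda_E$ sends to $1\in E^0(X)$.
\end{enumerate}
If in addition $\tau$ is $E$-orientable, they are also equivalent to:
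\begin{enumerate}[(a)]\setcounter{enumi}{3}
\item Cheng's map is an isomorphism $E_*(X)\cong E^{\dim M-\dim G-*}(X)$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item The spectra $K(n)$, $T(n)$ and $KU/p^k$, and finite wedges of them, are split at every prime. So Theorem \ref{main} contains (\ref{cheng}).
\item The spectra $\SSS$, $MU$, $KU$, $H\Fp$, $\bigvee_{n}K(n)$ and the Lubin--Tate spectra are not $p$-split. For them duality fails on \emph{every} closed orbifold with an isotropy group of order divisible by $p$.
\item The implication (b)$\Rightarrow$(a) combines Cheng's cell induction with Kuhn's Tate vanishing theorem \cite{Kuhn}. The substance of the theorem is the converse. The closest earlier result is \cite[Theorem B]{CSY1}, which classifies the ring spectra whose Bousfield localization has vanishing Tate constructions. Our proof uses the splitting theorem of \cite{CSY2}. The ring hypothesis is removed by an argument with phantom maps.
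\end{enumerate}
\end{remark}

\subsection{Duality for higher orbifolds}
Lubin--Tate theory does satisfy duality if homology is computed in the $K(n)$-local category. To cover this we let $L$ take values in a stable presentable $\infty$-category $\cC$. We also allow higher isotropy, so as to include the spaces studied by Hopkins and Lurie \cite{HL}.

A space is \emph{$m$-finite} if it is $m$-truncated, with finitely many components and finite homotopy groups. For $m\geq1$, the \emph{classifying space of a closed $m$-orbifold} will mean a space $Y$ with a map $Y\to EG\times_GM$ whose homotopy fibres are $m$-finite, where the action is almost free. We say that $\cC$ \emph{satisfies duality for closed $m$-orbifolds} if for every such $Y$ there is an equivalence
\[\colim_Y\,(L\otimes S^{-\tau})\simeq\lim_YL\]
natural in the local system $L\in\cC^Y$.

\begin{theorem}\label{higher}
Let $m\geq1$. A stable presentable $\infty$-category satisfies duality for closed $m$-orbifolds if and only if it is $m$-semiadditive. In particular, for every $Y$ as above and every $T(n)$-local spectrum $E$,
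\[L_{T(n)}(E\wedge Y_+)\simeq F(Y^{-\tau},E),\]
and likewise with $K(n)$ in place of $T(n)$.
\end{theorem}

This is a formal consequence of \cite{HL,CSY1} and the cell induction. It raises the question of whether the condition depends on $m$.

\subsection{The bootstrap conjecture}
Carmeli, Schlank and Yanovski conjectured that it does not. Their \emph{bootstrap conjecture} \cite[Conjecture 1.1.5]{CSY1} states that a stable presentable $p$-local $\infty$-category which is $1$-semiadditive is $m$-semiadditive for all $m$. They proved this under a boundedness assumption on chromatic height \cite[Theorem E]{CSY2}. In general it fails, and it fails at every step.

\begin{theorem}\label{strict}
For every prime $p$ and every $m\geq1$ there is a stable presentable $p$-local $\infty$-category which is $m$-semiadditive but not $(m+1)$-semiadditive. It satisfies duality for all closed $m$-orbifolds, but not for $K(\bZ/p,m+1)$.
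\end{theorem}

The construction is modelled on that of Yuan \cite{Yuan}. He used the Segal conjecture to equip the $p$-complete sphere with transfers along all maps of finite $p$-groups, sending a $G$-set to its set of orbits. Our example for $m=1$ keeps only the \emph{free} orbits. The link between such structures and the stable cohomotopy of Eilenberg--MacLane spaces was observed by Schlank \cite[\S1.1]{Yuan}. For $m\geq2$ we need a Segal conjecture in which source and target are arbitrary $p$-finite spaces, Theorem \ref{segal}.

Section \ref{sec:rec} collects the results that we quote. Section \ref{sec:tate} defines the duality map, relates it to Tate spectra and proves Theorem \ref{higher}. The main theorem is proved in section \ref{sec:proof}. Section \ref{sec:segal} treats the Segal conjecture, and section \ref{sec:ex} constructs the examples of Theorem \ref{strict}.

\section{Recollection on norm maps and semiadditivity}\label{sec:rec}

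Throughout, $\cC$ is a stable presentable $\infty$-category, and limits and colimits are homotopy limits and colimits. For a map of spaces $f$, the left and right adjoints of $f^*$ on local systems are written $f_!$ and $f_*$. An object with $G$-action is an object of $\cC^{BG}$.

\subsection{Norm maps}
References for this subsection are \cite{Klein}, \cite[\S I.4]{NS} and \cite{Cnossen}. If $f$ is a bundle of closed smooth manifolds with vertical tangent bundle $T_f$, Atiyah duality gives
\begin{equation}\label{atiyah}
f_*L\simeq f_!(L\otimes S^{-T_f}).
\end{equation}
Take $f:BK\to BG$ for a closed subgroup $K$ with Lie algebra $\kk$. We see that induced and coinduced objects agree up to a twist, and that
\begin{equation}\label{wirth}
(\Ind_K^GW)^{hG}\simeq(W\otimes S^{\g/\kk})^{hK}.
\end{equation}
The norm $N_W:(S^\g\otimes W)_{hG}\to W^{hG}$ is natural in $W\in\cC^{BG}$, and it is an equivalence when $W$ is induced from the trivial group. Its cofibre is the Tate construction $W^{tG}$. For spectra, restriction to a closed subgroup $K$ gives a map $W^{tG}\to W^{tK}$ compatible with $W^{hG}\to W^{hK}$ \cite{GM}.

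\subsection{Chromatic homotopy theory}
Put $K(\infty)=H\Fp$ and $T(0)=H\mathbb Q$. For $n\geq1$ we choose a finite ring spectrum $F(n)$ of type $n$ whose telescope $T(n)$ is a ring spectrum. The map $F(n)\to T(n)$ is a $T(n)$-equivalence. We use the following facts.
\begin{enumerate}[(C1)]
\item A ring spectrum $R$ with $MU\wedge R=0$ is zero \cite{DHS}. So is a $p$-local ring spectrum with $K(n)\wedge R=0$ for all $0\leq n\leq\infty$ \cite[Theorem 3]{HS}.
\item The finite $p$-local spectra of type $\geq n$ form the thick subcategory generated by $F(n)$ \cite{HS}. The fibre of $\SSS_{(p)}\to L^f_{n-1}\SSS$ is a filtered colimit of such spectra. A $p$-local spectrum $W$ is $L^f_{n-1}$-local if and only if $W\wedge F(n)=0$ \cite{Miller}.
\item The Tate construction of a $T(n)$-local spectrum with an action of a finite group is $T(n)$-acyclic \cite[Theorem 1.5]{Kuhn}.
\end{enumerate}

\subsection{Semiadditivity}
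Following \cite{HL}, a truncated space $A$ is \emph{$\cC$-ambidextrous} if its path spaces are, and the resulting norm map $\colim_A\to\lim_A$ is an equivalence. If $f$ has ambidextrous fibres then $f_!\simeq f_*$. The category $\cC$ is \emph{$m$-semiadditive} if all $m$-finite spaces are ambidextrous.
\begin{enumerate}[(S1)]
\item A truncated space $A$ with ambidextrous path spaces is ambidextrous if and only if $\lim_A$ preserves colimits \cite[Proposition 4.3.9]{HL}.
\item If $\cC$ is $p$-local and $K(\bZ/p,k)$ is ambidextrous for $1\leq k\leq m$, then $\cC$ is $m$-semiadditive \cite[Theorem 3.2.6]{CSY2}.
\item The categories $\Sp_{K(n)}$ and $\Sp_{T(n)}$ are $m$-semiadditive for all $m$ \cite{HL,CSY1}.
\item If $\cC$ is $1$-semiadditive and its mapping spectra are $L_N^f$-local, then $\cC\simeq\cC_0\times\dots\times\cC_N$, where the mapping spectra of $\cC_n$ are $T(n)$-local \cite[Theorem G]{CSY2}.
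\end{enumerate}

A space is \emph{$p$-finite} if it is $m$-finite for some $m$ and its homotopy groups are $p$-groups. Let $\cS_m$ be the $\infty$-category of $m$-truncated $p$-finite spaces. A ($p$-typical) \emph{$m$-commutative monoid} in $\cC$ is a functor $\Psi:\Span(\cS_m)\to\cC$ satisfying the Segal condition: restriction to the points of $A$ gives an equivalence $\Psi(A)\simeq\lim_A\Psi(pt)$. These form a stable presentable category $\CMon_m(\cC)$. The following is due to Harpaz \cite{Harpaz}; see \cite[Proposition 2.7]{Yuan} for the $p$-typical form.
\begin{enumerate}[(S1)]\setcounter{enumi}{4}
\item The functor $\CMon_m(-)$ is tensoring with an idempotent algebra in presentable $\infty$-categories. Evaluation at the point, $\CMon_m(\cC)\to\cC$, is an equivalence if and only if all spaces in $\cS_m$ are $\cC$-ambidextrous. In particular they are all $\CMon_m(\cC)$-ambidextrous.
\end{enumerate}

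\section{Tate spectra and the duality map}\label{sec:tate}

\subsection{The duality map}
Let $g:X\to BG$ be the projection, with fibre $M$. For $L\in\cC^X$, (\ref{atiyah}) identifies $(S^\g\otimes g_*L)_{hG}$ with $\colim_X(L\otimes S^{-\tau})$. We define
\[\lambda_L=N_{g_*L}.\]
For $L=E\wedge S^\tau$ we have $g_*L=E\wedge M_+\wedge S^{-\g}$. The norm of this spectrum is the map called $\alpha^G_{G,M}$ in \cite{Cheng}. It is identified with Cheng's Pontryagin--Thom map in \cite[Proposition 3.2]{Cheng}, whose proof uses no property of $K(n)$.

\begin{proposition}\label{cells}
Suppose that the action is almost free and that $(-)^{hH}:\cC^{BH}\to\cC$ preserves colimits for every stabilizer $H$. Then $\lambda_L$ is an equivalence for every $L\in\cC^X$.
\end{proposition}

\begin{proof}
Fix a stabilizer $H$. By (\ref{wirth}), $W\mapsto N_{\Ind_H^GW}$ is a natural transformation between colimit-preserving functors on $\cC^{BH}$. It is an equivalence on objects induced from the trivial group, and these generate $\cC^{BH}$ under colimits. So it is an equivalence for all $W$.

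The manifold $M$ is a finite $G$-CW complex \cite{Illman}, with cells $G/H\times D^k$ for stabilizers $H$. Hence $g_*L$ has a finite filtration whose subquotients are coinduced, and therefore induced, from stabilizers. The norm is an equivalence on each subquotient, so also on $g_*L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
Suppose $\cC$ is $m$-semiadditive, and let $f:Y\to X$ have $m$-finite fibres. Since $m\geq1$, Proposition \ref{cells} applies, and
\[\lim_YL=\lim_Xf_*L\simeq\colim_X(f_!L\otimes S^{-\tau})\simeq\colim_Y(L\otimes S^{-\tau}).\]
Conversely, take $G=1$ and $M=pt$. Duality implies that $\lim_A$ preserves colimits for every $m$-finite $A$. By (S1) and induction on the truncation level, all such $A$ are ambidextrous. The last statement follows from (S3), applied to $L=E\wedge S^\tau$.
\end{proof}

\subsection{Nilpotence of the Euler class}
Let $K$ be $C_p$ or $S^1$, let $V$ be its standard complex character, and let $a:S^0\to S^V$ be the inclusion. Since $S(\infty V)$ is a model for $EK$, every $W\in\Sp^{BK}$ satisfies
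\begin{equation}\label{tate}
W^{tK}\simeq\colim_k\,(W\wedge S^{kV})^{hK}.
\end{equation}
Give a spectrum $E$ the trivial action. We say that \emph{$a$ is nilpotent on $E$} if $E\wedge a^k:E\to E\wedge S^{kV}$ is null in $\Sp^{BK}$ for some $k$. The spectra with this property form a thick ideal; compare \cite[Theorem 2.3]{MNN}.

\begin{lemma}\label{ring}
\begin{enumerate}[(a)]
\item If $R$ is a homotopy ring spectrum, then $a$ is nilpotent on $R$ if and only if $1$ maps to zero in $\pi_0R^{tK}$.
\item If $a$ is nilpotent on a spectrum $E$, then it is nilpotent on $R=\End(E)$, and $W^{tK}=0$ for every $R$-module $W$ with $K$-action.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{tate}), $1$ maps to zero if and only if $a^k\cdot1=0$ in $\pi_0(R\wedge S^{kV})^{hK}$ for some $k$. Using the multiplication of $R$, this is equivalent to $R\wedge a^k=0$, which proves (a).

For $R=\End(E)$, the class $a^k\cdot1$ is the homotopy class of $E\wedge a^k$. So $R\wedge a^k=0$ for some $k$. A module $W$ is an equivariant retract of $R\wedge W$, so $W\wedge a^k=0$. Now (\ref{tate}) gives $W^{tK}=0$.
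\end{proof}

The next proposition replaces the unit element when $E$ is not a ring.

\begin{proposition}\label{phantom}
If the functor $Y\mapsto(E\wedge Y)^{hK}$ on $\Sp^{BK}$ preserves direct sums, then $a$ is nilpotent on $E$.
\end{proposition}

\begin{proof}
We first claim that there is an $l$ such that
\begin{equation}\label{uniform}
a^l:\pi_0(E\wedge Y)^{hK}\longrightarrow\pi_0(E\wedge Y\wedge S^{lV})^{hK}
\end{equation}
is zero for all $Y$. Suppose not. For each $l\geq0$ choose $W_l=E\wedge Y_l$ and $z_l\in\pi_0W_l^{hK}$ with $a^lz_l\neq0$. For $j\geq0$ put
\[W_{l,j}=W_l\wedge S^{\max(l-j,0)V},\qquad Z_j=\Big(\prod_lW_{l,j}\Big)\Big/\Big(\bigoplus_lW_{l,j}\Big).\]
These form towers in $j$. The map $W_{l,j+1}\to W_{l,j}$ is $a$ for $l>j$ and the identity otherwise. As $a$ is non-equivariantly null, each map $Z_{j+1}\to Z_j$ is null on underlying spectra. Therefore $\lim_jZ_j=0$.

The tower $W_{l,\bullet}$ has limit $W_l$, so the composite $\prod_lW_l\to\prod_lW_{l,0}\to Z_0$ factors through $\lim_jZ_j$ and is null. It follows that the element $(a^lz_l)_l$ of $\prod_l\pi_0W_{l,0}^{hK}$ lifts to $\pi_0(\bigoplus_lW_{l,0})^{hK}$. By hypothesis this group is $\bigoplus_l\pi_0W_{l,0}^{hK}$. So almost all $a^lz_l$ vanish, a contradiction. This proves the claim.

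Apply (\ref{uniform}) to $Y\wedge DF$, where $F$ runs over finite spectra with trivial action. It shows that $a^l:(E\wedge Y)^{hK}\to(E\wedge Y\wedge S^{lV})^{hK}$ is a phantom map for every $Y$. A composite of two phantom maps of spectra is null \cite{CS}. Taking $Y=S^0$ and $Y=S^{lV}$, we find that
\[E\longrightarrow E^{hK}\xrightarrow{\ a^{2l}\ }(E\wedge S^{2lV})^{hK}\]
is null. This map is adjoint to $E\wedge a^{2l}$.
\end{proof}

\section{Proof of main theorem}\label{sec:proof}

We first determine the spectra on which $a$ is nilpotent. For a complex oriented theory, the Thom isomorphism identifies $a^k\cdot1$ with $x^k$, where $x$ is the Euler class of $V$.

\begin{proposition}\label{circle}
If $K=S^1$ and $a$ is nilpotent on $E$, then $E=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{ring}, $a$ is nilpotent on $R=\End(E)$, hence on $R\wedge MU$. So $x^k=0$ in $(R\wedge MU)^*(BS^1)=(R\wedge MU)^*[[x]]$ for some $k$. This forces $R\wedge MU=0$, and $R=0$ by (C1).
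\end{proof}

\begin{proposition}\label{cyclic}
If $K=C_p$, then $a$ is nilpotent on $E$ if and only if $E$ is $p$-split.
\end{proposition}

\begin{proof}
We have $\SSS[1/p]^{tC_p}=0$. The spectrum $T(n)^{tC_p}$ is a $T(n)$-module and is $T(n)$-acyclic by (C3), so it vanishes too. By Lemma \ref{ring}(a), $a$ is nilpotent on $\SSS[1/p]$ and on each $T(n)$. It is then nilpotent on the thick ideal they generate, which contains all $p$-split spectra.

Conversely, suppose $a$ is nilpotent on $E$, and so on $E_{(p)}$. Let $R=\End(E_{(p)})$ and choose $k$ with $R\wedge a^k=0$.

\emph{Step 1: the height is bounded.} Suppose $K(n)\wedge R\neq0$ for some $1\leq n\leq\infty$. Then a suspension of $K(n)$ is a retract of $K(n)\wedge R$, so $x^k=0$ in $K(n)^*(BC_p)$. For $n=\infty$ the class $x$ is not nilpotent. For finite $n$ the ring is $K(n)^*[x]/(x^{p^n})$, so $p^n\leq k$.

Choose $N$ with $p^{N+1}>k$. The ring spectrum $R\wedge F(N+1)$ is $K(n)$-acyclic for all $0\leq n\leq\infty$, so it is zero by (C1). Hence $F(N+1)$ annihilates every $R$-module. By (C2), the mapping spectra of $\cC=\LMod_R$ are $L_N^f$-local.

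\emph{Step 2: the splitting.} By Lemma \ref{ring}(b) and (S2), $\cC$ is $1$-semiadditive. So (S4) gives $\cC\simeq\cC_0\times\dots\times\cC_N$. Decompose the modules $R=\bigvee R_n$ and $E_{(p)}=\bigvee E_n$ accordingly. The underlying spectrum of $W\in\cC_n$ is the mapping spectrum from $R_n$ to $W$, so it is $T(n)$-local. In particular $E_0$ is rational.

\emph{Step 3: the summands.} Let $n\geq1$. If $Z$ is a $T(n)$-acyclic spectrum, then $R_n\wedge Z\in\cC_n$ is both $T(n)$-local and $T(n)$-acyclic, so it is zero. This has two consequences. First, $R_n\wedge F(n)\simeq R_n\wedge T(n)$. Second, $R_n\wedge L^f_{n-1}\SSS=0$, so by (C2) $R_n$ is a filtered colimit of modules $R_n\wedge F$ with $F$ finite of type $\geq n$.

Being a retract of $R$, the module $R_n$ is compact. So it is a retract of one such $R_n\wedge F$. By (C2) and the first consequence, $R_n$ lies in the thick ideal generated by $T(n)$. The action map $R\wedge E_n\to E_n$ is $R$-linear, so it vanishes on $R_j\wedge E_n$ for $j\neq n$. Thus the spectrum $E_n$ is a retract of $R_n\wedge E_n$ and lies in the same ideal.

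Finally, each $E_n$ with $n\geq1$ is killed by a power of $p$. So $E^\wedge_p=E_1\vee\dots\vee E_N$ and $E^\wedge_p[1/p]=0$. The arithmetic square gives $E\simeq E[1/p]\vee E_1\vee\dots\vee E_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(b)$\Rightarrow$(a). Let $\cC=\LMod_{\End(E)}$, and let $H$ be a stabilizer. For each prime $p$ dividing $|H|$, Proposition \ref{cyclic} and Lemma \ref{ring}(b) show that $(-)^{hC_p}$ preserves colimits on $\cC^{BC_p}$. Iterating along a central series, the same holds for a Sylow $p$-subgroup $H_p$ of $H$.

If $H\neq1$, choose integers $n_p$ with $\sum n_p[H:H_p]=1$. For $W\in\cC^{BH}$, the corresponding combination of the maps $W\to\Coind_{H_p}^HW\simeq\Ind_{H_p}^HW\to W$ is the identity on underlying objects, and so is an equivalence. Hence $(-)^{hH}$ is a retract of $\bigoplus_p(-)^{hH_p}$ and preserves colimits. Now apply Proposition \ref{cells} to the local system of $\End(E)$-modules $E\wedge L$.

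(a)$\Rightarrow$(b). Let $K\subset G$ be a copy of $C_p$ or $S^1$ that fixes a point $z\in M$, and let $i:BK\to X$ be the resulting map. For $Y\in\Sp^{BK}$, (\ref{atiyah}) gives
\[g_*(E\wedge i_!Y)\simeq\Ind_K^G(E\wedge Y\wedge S^{-T_zM}).\]
By (\ref{wirth}),
\[\lim_X\,(E\wedge i_!Y)\simeq(E\wedge Y\wedge S^{\g/\kk-T_zM})^{hK}.\]
By (a), the left side preserves colimits in $Y$. The sphere on the right is invertible, so Proposition \ref{phantom} shows that $a$ is nilpotent on $E$.

Since $E\neq0$, Proposition \ref{circle} rules out $K=S^1$. A compact Lie group containing no circle is finite, so the action is almost free. If $p$ divides the order of a stabilizer we may take $K=C_p$, and $E$ is $p$-split by Proposition \ref{cyclic}.

Clearly (a) implies (c). Assume (c). Since $\lambda_E$ is the norm of $F(M_+,E)$, the unit maps to zero in $F(M_+,E)^{tG}$. Restricting to $K$ and evaluating at $z$, it maps to zero in $E^{tK}$. So $a$ is nilpotent on $E$ by Lemma \ref{ring}(a), and (b) follows as before.

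Finally, an orientation gives an equivalence of local systems $E\wedge S^\tau\simeq\Sigma^dE$, where $d=\dim M-\dim G$. This identifies Cheng's map with $\Sigma^d\lambda_E$, so (a)$\Rightarrow$(d)$\Rightarrow$(c).
\end{proof}

\begin{remark}
For general $E$ we do not know whether the single map $\lambda_{E\wedge S^\tau}$ detects (b) when $\tau$ is not orientable. For $E=K(n)$ with $n\geq1$ it does. The left side of (\ref{cheng}) has countable dimension over $K(n)_*$, and the right side is a dual vector space. So (\ref{cheng}) forces $K(n)^*(X)$ to be finite dimensional. If a stabilizer contained a circle, some Chern class of a faithful representation of $G$ would restrict to a non-zero element of the ideal $(x)\subset K(n)^*[[x]]$. Its powers would be linearly independent, a contradiction.
\end{remark}

\section{The Segal conjecture for $p$-finite spaces}\label{sec:segal}

Fix a prime $p$. In this section and the next, a monoid is an $E_\infty$-monoid in spaces. Write $\Free(Y)=\coprod_n(Y^n)_{h\Sigma_n}$ for the free monoid on $Y$. For a monoid $P$, let $\mathbf K(P)$ be the $p$-completion of the connective spectrum given by its group completion. The functor $\mathbf K$ preserves finite sums and cofibre sequences, and $\mathbf K\Free(Y)=(\Sigma^\infty_+Y)^\wedge_p$.

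Let $Y$ be a local system of spaces on a $p$-finite space $A$. A point of $\lim_A\Free(Y)$ is a finite covering $B\to A$ together with a section of $Y$ over $B$. Splitting $B$ into components gives
\begin{equation}\label{conn}
\lim_A\Free(Y)\simeq\Free(C(A,Y)),\qquad C(A,Y)=\coprod_{B}\Gamma(B,Y)_{h\Aut(B/A)}.
\end{equation}
Here $B$ runs over the finitely many isomorphism classes of connected coverings, and each $\Aut(B/A)$ is a finite $p$-group. If $Y$ takes values in $\cS_d$ with $d\geq1$, then $C(A,Y)\in\cS_d$. Consider the comparison map
\[\theta_{A,Y}:\mathbf K\big(\lim_A\Free(Y)\big)\longrightarrow\lim_A\mathbf K\Free(Y).\]

\begin{theorem}\label{segal}
Let $A$ be $p$-finite. Then $\theta_{A,Y}$ is an equivalence in each of the following cases:
\begin{enumerate}[(a)]
\item $Y$ takes values in $p$-finite spaces;
\item $Y$ is constant, with value a connected space that has finite fundamental group and $p$-finite universal cover.
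\end{enumerate}
\end{theorem}

For $A=BG$ and $Y=pt$ this is Carlsson's theorem \cite{Carlsson}, and for $Y=B\Gamma$ it is due to Lewis, May and McClure \cite{LMM}. For simply connected $A$ and $Y=pt$ it is a theorem of Lee; see \cite[\S1.1]{Yuan}. As far as we recall, versions with $A=BG$ and more general targets go back to unpublished work of Lannes, and we claim no novelty for $A=BG$. Other recent extensions of the Segal conjecture are in \cite{BS,Sub,Nik}. We deduce the theorem from the Segal conjecture for smash powers and the following convergence lemma.

\begin{lemma}\label{conv}
Let $Y^\bullet$ be a cosimplicial object of $\cS_d$, and put $Y=\Tot Y^\bullet$. Then $(\Sigma^\infty_+Y)^\wedge_p\simeq\Tot\,(\Sigma^\infty_+Y^\bullet)^\wedge_p$.
\end{lemma}

\begin{proof}
Each $\Tot_rY^\bullet$ is a finite limit, and it equals $Y$ for $r>d+1$. In particular $Y$ is $p$-finite. A finite $p$-group acts nilpotently on any finite dimensional $\Fp$-vector space. So by the Eilenberg--Moore theorem \cite{Dwyer}, the functor $C^*(-;\Fp)$ takes finite limits of $p$-finite spaces to finite colimits of $E_\infty$-algebras over $\Fp$.

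Letting $r\to\infty$, we find that $C^*(Y;\Fp)$ is the geometric realization of $C^*(Y^\bullet;\Fp)$ in $E_\infty$-algebras. Realizations are computed in $\Fp$-modules. All the spaces have finite type, so dualizing gives
\[H\Fp\wedge Y_+\simeq\Tot\,(H\Fp\wedge Y^\bullet_+).\]
For $j\geq1$, the spectrum $H\Fp^{\wedge j}$ is a wedge of spectra $\Sigma^{d_i}H\Fp$ with finitely many $d_i$ below any bound. Hence $H\Fp^{\wedge j}\wedge T\simeq\prod_i\Sigma^{d_i}H\Fp\wedge T$, naturally in connective spectra $T$. So the displayed equivalence holds with $H\Fp^{\wedge j}$ in place of $H\Fp$. Finally $T^\wedge_p=\Tot(H\Fp^{\wedge\bullet+1}\wedge T)$ for connective $T$, and the two totalizations commute.
\end{proof}

\begin{proof}[Proof of Theorem \ref{segal}(a)]
\emph{Step 1: fibrations.} Let $f:A\to A'$ be a map of $p$-finite spaces, with fibres $A_s$. By (\ref{conn}), $f_*\Free(Y)=\Free(Y')$, where $Y'$ is the local system $s\mapsto C(A_s,Y)$ of $p$-finite spaces. The comparison map factors as
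\begin{equation}\label{fubini}
\theta_{A,Y}=\big(\lim_{s\in A'}\theta_{A_s,Y}\big)\circ\theta_{A',Y'}.
\end{equation}
So (a) holds for $A$ if it holds for $A'$ and for the fibres. It is clear for finite sets. Every connected $p$-finite space is built by finitely many fibrations with fibres $K(\bZ/p,k)$, $k\geq1$. We may therefore take $A=K(\bZ/p,k)$ and argue by induction on $k$.

\emph{Step 2: reduction to coinduced systems.} Let $q:pt\to A$ be a base point and $T=q_*q^*$. The coaugmented cosimplicial local system $Y\to T^{\bullet+1}Y$ splits after applying $q^*$. So it is a limit diagram, and it remains one after applying $\mathbf K\Free$ fibrewise. Thus the target of $\theta_{A,Y}$ is the totalization of the targets of $\theta_{A,T^{\bullet+1}Y}$.

The same is true of the sources. Indeed $C(A,-)$ preserves totalizations, because sections preserve all limits, while homotopy orbits and disjoint unions preserve limits over weakly contractible categories. If $Y$ takes values in $\cS_d$ with $d\geq1$, then so does each $T^{n+1}Y$. So Lemma \ref{conv} applies to $C(A,T^{\bullet+1}Y)$. It therefore suffices to treat $Y=q_*Z$ for a $p$-finite space $Z$.

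\emph{Step 3: $k=1$.} Here $q_*Z$ is $Z^p$ with the cyclic action, and $C(A,q_*Z)=Z\amalg(Z^p)_{hC_p}$. On the second summand $\theta$ is the transfer, that is, the norm of $\Sigma^\infty_+Z^p$. On the first it is induced by the diagonal. So $\theta$ is an equivalence if and only if the diagonal induces a $p$-adic equivalence
\[\Sigma^\infty_+Z\longrightarrow\big((\Sigma^\infty_+Z)^{\wedge p}\big)^{tC_p}.\]
This map is the Tate diagonal \cite[Lemma IV.3.1]{NS}. The Tate diagonal is a $p$-adic equivalence for every bounded below spectrum, by \cite{LNR} and \cite[Theorem III.1.7]{NS}.

\emph{Step 4: $k\geq2$.} Apply (\ref{fubini}) to the map $q:pt\to A$ and the space $Z$. The fibres are $K(\bZ/p,k-1)$, for which (a) holds by induction, and $\theta_{pt,Z}$ is the identity. So $\theta_{A,Y'}$ is an equivalence, where $Y'(s)=C(q^{-1}(s),Z)$. The one-sheeted covering of $q^{-1}(s)$ contributes the summand $q_*Z$ to $Y'$, so $Y'=q_*Z\amalg Y''$. Then $\theta_{A,Y'}=\theta_{A,q_*Z}\oplus\theta_{A,Y''}$, and $\theta_{A,q_*Z}$ is an equivalence.
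\end{proof}

\begin{proof}[Proof of Theorem \ref{segal}(b)]
Let $\widetilde Y\to Y$ be the covering defined by a Sylow $p$-subgroup of $\pi_1Y$. Its degree $e$ is prime to $p$, and $\widetilde Y$ is $p$-finite. Let $\phi$ be the composite map of monoids
\[\Free(Y)\longrightarrow\Free(\widetilde Y)\longrightarrow\Free(Y),\]
where the first map sends a point to the sum of its preimages. The comparison map is natural in maps of monoids. If $\phi$ acts invertibly on the source and target of $\theta_{A,Y}$, then $\theta_{A,Y}$ is a retract of $\theta_{A,\widetilde Y}$, and (a) finishes the proof.

On the mod $p$ homology of $\mathbf K\Free(Y)$, the map $\phi$ is multiplication by $e$. So it acts invertibly on the target.

On the source, $\phi$ sends a point $(A\leftarrow B\to Y)$ of $C(A,Y)$ to the sum of the components of $B\times_Y\widetilde Y$. These have degree over $A$ at least that of $B$. Those of equal degree are copies of $B$, indexed by the lifts of $B\to Y$ to $\widetilde Y$. So $\phi$ preserves the finite filtration by degree. On each subquotient it is the transfer followed by the projection, for the finite covering whose fibres are these sets of lifts. Since $\pi_1B$ is a $p$-group, the number of lifts is congruent to $e$ modulo $p$. Thus $\phi$ is an isomorphism on the mod $p$ homology of each subquotient, and it acts invertibly on the source.
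\end{proof}

\section{Some examples beyond the chromatic range}\label{sec:ex}

Fix $m\geq1$. We construct an $m$-commutative monoid that cannot be extended to an $(m+1)$-commutative monoid, and deduce Theorem \ref{strict}.

\subsection{Construction}
For $A\in\cS_m$ let $P(A)$ be the space of maps $D\to A$ with $D\in\cS_m$. Under disjoint union it is a monoid, free on the maps with $D$ connected. This defines a functor from $\Span(\cS_m)$ to monoids, namely the functor corepresented by the point. A span $A\xleftarrow{f}B\to A'$ sends $D\to A$ to the composite $f^*D\to B\to A'$.

Call $D\to A$ \emph{large} if every component of every fibre has $\pi_m\neq0$, and \emph{small} if every such component has $\pi_m=0$. If $D$ is connected, all these components are equivalent. Since $\pi_{m+1}A=0$, their $\pi_m$ is the kernel of $\pi_mD\to\pi_mA$. This has three consequences.
\begin{enumerate}[(i)]
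\item We have $P(A)=N(A)\oplus P'(A)$, where $N(A)$ consists of the large maps and $P'(A)$ of the small ones.
\item Both summands are preserved by pullback.
\item A large map remains large after composition with any $A\to A'$.
\end{enumerate}
So $N$ is a subfunctor of $P$ on $\Span(\cS_m)$. Let $Q=P/N$ be its cofibre in monoids. The map $P'(A)\to Q(A)$ is an equivalence, natural with respect to pullback.

Let $\mathcal F$ be the set of homotopy types of connected spaces in $\cS_{m-1}$. Sorting the components of the fibres by type gives
\begin{equation}\label{types}
Q(A)\simeq\bigoplus_{F\in\mathcal F}P_F(A),\qquad P_F(A)=\lim_A\Free(B\!\Aut F),
\end{equation}
naturally with respect to pullback. The space of self-maps of $F$ lies in $\cS_{m-1}$. So $B\!\Aut F$ is $m$-finite and satisfies the hypothesis of Theorem \ref{segal}(b). By (\ref{conn}), $P_F(A)$ is free on a space with finitely many components.

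For $m=1$ the set $\mathcal F$ has one element. For $m\geq2$ it is infinite, and we must replace the sum in (\ref{types}) by a product. Call a map of free monoids $\Free(Y)\to\Free(Y')$ \emph{proper} if each component of $Y'$ occurs in the image of only finitely many components of $Y$.

\begin{lemma}\label{proper}
\begin{enumerate}[(a)]
\item The functor $Q$ sends every span to a proper map.
\item On the category of free monoids and proper maps there is a functor $\widehat{\mathbf K}$ with $\widehat{\mathbf K}\Free(Y)=\prod_{c\in\pi_0Y}\mathbf K\Free(Y_c)$. It agrees with $\mathbf K$ on the monoids with $\pi_0Y$ finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix a span $A\xleftarrow{f}B\to A'$ and a connected $D'\to A'$. Suppose that $D'$ is a component of $f^*D$ for a connected small $D\to A$. This gives a map $D'\to B$, and there are only finitely many of these up to homotopy. A component of a fibre of $D'\to B$ is also a component of a fibre of $D\to A$. So $D$ belongs to one of finitely many summands $P_F(A)$, each of which has finitely many generators up to equivalence.

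(b) Consider the pairs $\Free(U)\subset\Free(Y)$, where $U$ is the union of all but finitely many components of $Y$. Morphisms are the proper maps that respect the submonoids. The preimage of such a submonoid under a proper map is again of this form. So the forgetful functor from pairs to free monoids is a cartesian fibration. Let $\widehat{\mathbf K}$ be the right Kan extension along it of the functor sending a pair to the cofibre $\mathbf K\Free(Y)/\mathbf K\Free(U)$. Right Kan extension along a cartesian fibration is the limit over the fibres. Here that is the limit over $U$, which is the stated product.
\end{proof}

Define $\Psi=\widehat{\mathbf K}\circ Q:\Span(\cS_m)\to\Sp_{(p)}$.

\begin{proposition}\label{example}
\begin{enumerate}[(a)]
\item The functor $\Psi$ is an $m$-commutative monoid, and
\[\Psi(pt)=\prod_{F\in\mathcal F}(\Sigma^\infty_+B\!\Aut F)^\wedge_p\neq0.\]
\item The span $pt\leftarrow K(\bZ/p,m)\to pt$ acts on $\Psi(pt)$ by zero.
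\item For $Z=K(\bZ/p,m+1)$, the diagonal $\Psi(pt)\to\lim_Z\Psi(pt)$ is an equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The projections $Q(A)\to P_F(A)$ of (\ref{types}) are proper and natural with respect to pullback. They give $\Psi(A)\simeq\prod_F\mathbf K(P_F(A))$, and they identify the Segal map of $\Psi$ with $\prod_F\theta_{A,B\!\Aut F}$. This is an equivalence by Theorem \ref{segal}(b).

(b) The span sends $D$ to $D\times K(\bZ/p,m)$, which is large over the point. The zero component of a free monoid is contractible. So the induced endomorphism of $Q(pt)$ factors through the zero monoid, and $\widehat{\mathbf K}(0)=0$.

(c) The space $\Free(B\!\Aut F)$ is $m$-truncated and $Z$ is $m$-connected. So the diagonal $\Free(B\!\Aut F)\to\lim_Z\Free(B\!\Aut F)$ is an equivalence. Apply $\mathbf K$ and Theorem \ref{segal}(b) with $A=Z$, and take the product over $F$.
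\end{proof}

\subsection{Proof of Theorem \ref{strict}}
Let $\cC=\CMon_m(\Sp_{(p)})$. It is stable, presentable and $p$-local, and it is $m$-semiadditive by (S5) and (S2). By Theorem \ref{higher} it satisfies duality for closed $m$-orbifolds.

Suppose that $\cC$ is $(m+1)$-semiadditive. By (S5), the object $\Psi\in\cC$ lifts to $\CMon_{m+1}(\cC)$. Composing this lift with the limit-preserving evaluation functor $\cC\to\Sp_{(p)}$ gives an $(m+1)$-commutative monoid $\widetilde\Psi$ in spectra. The two evaluation functors $\CMon_m(\CMon_m(\Sp_{(p)}))\to\CMon_m(\Sp_{(p)})$ agree, by the idempotence in (S5). So $\widetilde\Psi$ restricts to $\Psi$ on $\Span(\cS_m)$.

Let $Z=K(\bZ/p,m+1)$, with base point $q:pt\to Z$ and projection $r:Z\to pt$. The functor $\widetilde\Psi$ provides a restriction and two transfers,
\[q^*:\widetilde\Psi(Z)\to\Psi(pt),\qquad q_!:\Psi(pt)\to\widetilde\Psi(Z),\qquad r_!:\widetilde\Psi(Z)\to\Psi(pt).\]
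By the Segal condition and Proposition \ref{example}(c), $q^*$ is an equivalence. The composite $q^*q_!$ is induced by the span $pt\leftarrow\Omega Z\to pt$, so it is zero by Proposition \ref{example}(b). Hence $q_!=0$. But $r_!q_!$ is the identity of $\Psi(pt)$, which is a non-zero spectrum. This contradiction shows that $\cC$ is not $(m+1)$-semiadditive.

By (S2), $Z$ is then not $\cC$-ambidextrous. By (S1), $\lim_Z$ does not preserve colimits, so duality fails for $Z$. \qed

\begin{remark}
For $m=1$ the spectrum $\Psi(pt)$ is the $p$-complete sphere. The transfer $\Psi(BG)\to\Psi(pt)$ sends the class of a finite $G$-set to its number of free orbits. In this case the proof needs only the theorems of Carlsson and Lee. The span $pt\leftarrow BC_p\to pt$ acts by $0$, whereas it acts by $1$ on Yuan's sphere and by $p^{n-1}$ on Lubin--Tate theory of height $n$ \cite{CSY1}.
\end{remark}

\end{document}
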